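\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\KK}{\mathbb K}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fY}{\mathfrak Y}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\im}{im}

\theoremstyle{plain}
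\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Base point free theorem without bigness over $\Fp$]
{Base point free theorem without bigness for threefolds over the algebraic closure of a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,\Delta)$ be a projective log pair of dimension three over the algebraic closure of a finite field, with coefficients at most one. We show that a nef line bundle $L$ is semiample as soon as $L-(K_X+\Delta)$ is nef. There is no assumption of bigness, and no restriction on the singularities or on the characteristic.
\end{abstract}

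\maketitle

\section{Introduction}

Semiample line bundles are nef, and much of the minimal model program rests on partial converses to this fact. The base point free theorem and the abundance conjecture both concern a nef divisor $L$ on a pair $(X,\Delta)$ for which $L-(K_X+\Delta)$ is nef. The former asks this difference to be big and the latter asks it to vanish, and both restrict the singularities. Martinelli, Nakamura and Witaszek found that none of these restrictions is needed for surfaces over $\Fp$ \cite[Theorem 1.4]{MNW}.

For threefolds over $\Fp$, Keel \cite{Keel} proved semiampleness when $L$ is big and $\lfloor\Delta\rfloor=0$. The main theorem of \cite{MNW} keeps the bigness of $L$ and allows coefficients equal to one, provided that the pair is log canonical or the components of $\lfloor\Delta\rfloor$ are normal. For log canonical pairs it is enough that $L-(K_X+\Delta)$ be big, by Nakamura and Witaszek \cite{NW} if $p>5$ and by Witaszek \cite[Theorems 5 and 4.16]{Wit} if $p>2$.

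Without bigness, most work concerns $L=K_X+\Delta$. Abundance for log canonical threefolds with $p>3$ is known in numerical dimension different from one (see \cite{XZ,Xu}). Numerical dimension one is treated in the recent preprints \cite{OA3}, for $p>3$, and \cite{BWX}, for $p>42$. For an arbitrary nef difference, the problem is a form of the generalised abundance conjecture of Lazi\'c and Peternell \cite{LP}. A proof of that conjecture in characteristic zero, for klt pairs with $K_X+\Delta$ pseudo-effective, is given in the preprint \cite{OA2}.

Our main result removes the assumptions on bigness, singularities and characteristic. We write $\Delta^{>1}$ for the part of $\Delta$ with coefficients greater than one.

\begin{theorem}\label{main}
Let $p$ be any prime and let $(X,\Delta)$ be a projective log pair of dimension three over $\Fp$. Let $L$ be a line bundle on $X$ such that $L$ and $L-(K_X+\Delta)$ are nef.
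\begin{enumerate}
\item If the coefficients of $\Delta$ are at most one, then $L$ is semiample.
\item In general, $L$ is semiample if and only if $L|_{\Supp\Delta^{>1}}$ is semiample.
\end{enumerate}
\end{theorem}

In particular, the question in \cite[Remark 1.3]{MNW} has an affirmative answer. We also obtain the following.

\begin{corollary}\label{cor}
Let $(X,\Delta)$ be a projective log pair of dimension three over $\Fp$ with coefficients at most one.
\begin{enumerate}
\item If $K_X+\Delta$ is nef, then it is semiample.
\item If $-(K_X+\Delta)$ is nef, then every nef line bundle on $X$ is semiample. This applies to all Calabi--Yau threefolds over $\Fp$.
\end{enumerate}
\end{corollary}

\begin{remark}\label{sharp}
Theorem \ref{main}(1) is sharp in three respects. It fails over every other algebraically closed field, it fails if one coefficient $1+\epsilon$ is allowed, and it fails for normal fourfolds with $\Delta=0$ (Section \ref{s:examples}). Our fourfold is not log canonical. We do not know whether the theorem holds for log canonical pairs of higher dimension.
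\end{remark}

The paper is arranged as follows. Section \ref{s:prelim} collects known results. In Section \ref{s:glue} we prove a gluing criterion on surfaces and deduce the theorem for big $L$. Section \ref{s:small} treats nef dimension at most two. It remains to exclude the case where $L$ has nef dimension three but is not big. In that case, Section \ref{s:model} gives a smooth model with strongly semistable cotangent bundle, and Section \ref{s:nonvan} produces an effective divisor on it. We reach a contradiction in Section \ref{s:two} for numerical dimension two and in Section \ref{s:one} for numerical dimension one. Section \ref{s:proof} puts the cases together, and Section \ref{s:examples} contains the examples. We use neither flips nor any abundance theorem for threefolds. Ideas taken from other work are credited where they appear.

\subsection*{Notation and conventions}
\begin{itemize}
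\item We put $k=\Fp$ and fix an uncountable algebraically closed field $\KK\supset k$. A $\KK$-point of a $k$-variety is \emph{generic} if it lies over the generic point.
\item A \emph{log pair} $(X,\Delta)$ consists of a normal variety and a $\QQ$-divisor $\Delta\ge0$ with $K_X+\Delta$ $\QQ$-Cartier.
\item We identify line bundles with divisors and often omit pullbacks. The absolute Frobenius is denoted by $F$.
\item A closed subset is \emph{$L$-trivial} if $L$ is numerically trivial on it. The numerical dimension of a nef divisor $L$ is denoted by $\nu(L)$.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{Semiampleness over $\Fp$}
The following facts will be used without comment. Numerically trivial line bundles on projective $k$-schemes are torsion, and nef and big line bundles on projective surfaces over $k$ are semiample \cite[Lemma 2.16, Corollary 0.3]{Keel}. A $p$-power of any section descends along a finite universal homeomorphism, and semiampleness on a normal variety can be tested after a proper surjection \cite[Lemmas 1.4, 2.10]{Keel}. A projective threefold has a projective resolution which is an isomorphism over the regular locus \cite{CP}.

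\begin{theorem}[{\cite[Theorems 1.4 and 4.1]{MNW}}]\label{mnw}
Let $(X,\Delta)$ be a projective log pair over $k$, and let $L$ be a line bundle with $L$ and $L-(K_X+\Delta)$ nef. Then $L$ is semiample in each of the following cases:
\begin{enumerate}
\item $\dim X=2$;
\item $\dim X=3$, both divisors are big, and $L|_{\Supp\lfloor\Delta\rfloor}$ is semiample.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Corollaries 2.12 and 2.14]{Keel}}]\label{keel}
A nef line bundle $L$ on a reduced projective $k$-scheme $S$ of dimension two is semiample in each of the following cases:
\begin{enumerate}
\item $S=S_1\cup S_2$ with $S_i$ closed and $L|_{S_i}$ semiample, and the map associated to $L|_{S_2}$, restricted to $S_1\cap S_2$, has only finitely many disconnected fibres;
\item $L$ is semiample on the normalization, and the associated map, restricted to the conductor, has only finitely many disconnected fibres.
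\end{enumerate}
\end{theorem}

\begin{lemma}\label{surface}
Let $N$ be a nef $\QQ$-Cartier divisor on a normal projective surface $S$ over $k$. If $K_S\cdot N\le0$, then $N$ is semiample.
\end{lemma}
\begin{proof}
We may assume that $S$ is smooth, $N$ is Cartier, $N^2=0$, $N\not\equiv0$, and no $(-1)$-curve is $N$-trivial. If some $K_S$-negative extremal ray is $N$-trivial, then $S$ is ruled and $N$ is numerically a multiple of a fibre. Otherwise $K_S+3N$ is nef by the cone theorem, hence proportional to $N$ by the Hodge index theorem. Then Theorem \ref{mnw}(1) applies to a multiple of $N$.
\end{proof}

\subsection{Intersection numbers}
If $B\not\equiv0$ is nef on a smooth projective threefold, the form $(x,y)\mapsto B\cdot x\cdot y$ on numerical classes has exactly one positive eigenvalue. It is nondegenerate if $B$ is ample. We also refer to this as the Hodge index theorem. For $N$ nef and $H$ nef and big on a threefold, the Khovanskii--Teissier inequalities give
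\begin{equation}\label{KT}
N\cdot H^2\le\lambda H^3\quad\Longrightarrow\quad N^i\cdot H^{3-i}\le\lambda^iH^3\quad(0\le i\le3).
\end{equation}

\subsection{Nef dimension}
A nef line bundle $L$ on a normal projective $k$-variety $X$ has a \emph{nef reduction map} $f\colon X\dashrightarrow Z$ defined over $k$ \cite[Section 2.3]{Wit}. Over a dense open subset of $Z$, this map is proper, satisfies $f_*\OO=\OO$, and has $L$-trivial fibres. It contracts every $L$-trivial curve through a generic point of $X$. The \emph{nef dimension} is $n(L)=\dim Z$.

\begin{theorem}[Miyaoka--Mori, {\cite[Theorem II.5.8]{Kol96}}]\label{bb}
Let $\Gamma$ be a curve in the smooth locus of a normal projective threefold $Y$, with $K_Y\cdot\Gamma<0$, and let $L$ be nef. Every point of $\Gamma$ lies on a rational curve of $L$-degree at most $6\,(L\cdot\Gamma)/(-K_Y\cdot\Gamma)$.
\end{theorem}

\subsection{Slopes and foliations}
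Let $Y$ be a smooth projective threefold, and let $\gamma=D_1\cdot D_2\not\equiv0$ with $D_1,D_2$ nef. Put $\mu_\gamma(\cW)=c_1(\cW)\cdot\gamma/\rk\cW$ and
\[
\mu^\infty_\gamma(\cW)=\sup\{p^{-e}\mu_\gamma(\cS) : e\ge0,\ 0\ne\cS\subset F^{e*}\cW\}.
\]
A torsion-free sheaf is \emph{strongly $\gamma$-semistable} if $\mu_\gamma^\infty=\mu_\gamma$. We write $\disc=c_1^2-2\rk\cdot\ch_2$.

\begin{theorem}[{\cite[Theorems 3.2, 2.7 and 6.1]{Lan04}, \cite[Theorem 3.7]{Sun}}]\label{langer}\leavevmode
\begin{enumerate}
\item If $\cW$ is strongly $\gamma$-semistable, then $\disc(\cW)\cdot D_2\ge0$.
\item For $H$ ample, $\mu^\infty_{H^2}$ is additive on tensor products of vector bundles.
\item For a vector bundle $\cW$, the bundle $F^*F_*\cW$ has a filtration with quotients $\cW\otimes T^l(\Omega_Y)$, $0\le l\le3(p-1)$. Here $T^l(\Omega_Y)\subset\Omega_Y^{\otimes l}$ is associated to a representation of $\mathrm{GL}_3$.
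\end{enumerate}
\end{theorem}

On any smooth variety $Y$, a saturated subsheaf $\cF\subset T_Y$ closed under brackets and $p$-th powers defines a finite map $\pi\colon Y\to Y/\cF$ to a normal variety. The Frobenius factors through $\pi$, and by \cite{Eke}
\begin{equation}\label{foliation}
\pi^*K_{Y/\cF}=K_Y-(p-1)c_1(\cF).
\end{equation}

\section{Gluing on surfaces and big line bundles}\label{s:glue}

Let $S$ be a reduced projective $k$-scheme of pure dimension two with normalization $\overline S$. Let $L$ be a line bundle on $S$ which is semiample on $\overline S$, with associated map $g\colon\overline S\to Z$. We define the \emph{graph of $(S,L)$}. Its vertices are the generic $\KK$-points $z$ of the one-dimensional components of $Z$. Put $\Gamma_z=g^{-1}(z)$. Two distinct vertices are adjacent if the images of their curves in $S_\KK$ meet. The graph is locally finite, and $\Aut(\KK/k)$ acts on it. Each $\Gamma_z$ is an integral curve of self-intersection zero in the smooth locus of $\overline S_\KK$, so $K_{\overline S}\cdot\Gamma_z\ge-2$.

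The next criterion takes the place of the finite group actions used in \cite[Section 5]{MNW}.

\begin{proposition}\label{glue}
Assume that in each infinite connected component of the graph, at most three vertices lie at any given distance from any given vertex. Then $L$ is semiample.
\end{proposition}
\begin{proof}
By Theorem \ref{keel}, components of $S$ whose image in $Z$ is a point or a surface can be added one at a time. So we may assume that $Z$ is a disjoint union of smooth curves and $L|_{\overline S}=g^*N$ with $N$ ample. Let $R$ be the normalization of the closure of the complement of the diagonal in $(\overline S\times_S\overline S)_{\rm red}$. It has dimension at most one, and its two maps $p_1,p_2\colon R\to Z$ satisfy $p_1^*N\cong p_2^*N$.

We claim that all components of the graph are finite. Let $z,z'$ lie in an infinite component, and let $B\subset Z\times Z$ be the integral $k$-curve with generic point $(z,z')$. Following a path from $z$ to $z'$, we see that the two pullbacks of $N$ to $B$ have the same degree. All generic points of $B$ are conjugate, so $B$ determines the distance between $z$ and $z'$. By assumption both projections of $B$ have separable degree at most three. One of them is separable, so $B$ has bounded degree. Let $k_0$ be a finite field over which $S$, $g$ and the components of $Z$ are defined. The assumption also shows that $B$ has at most three conjugates over $k_0$. Hence there are finitely many possible $B$, and distances are bounded. This proves the claim.

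Fix a finite map $\psi\colon Z\to\PP^1$. For a vertex $z$, consider the elementary symmetric functions of the values $\psi(z')$, where $z'$ runs over the component of $z$. They are $\Aut(\KK/k)$-equivariant in $z$, hence purely inseparable over $k(z)$, and one of them does not lie in $k$. Choosing one for each orbit of components and taking a $p$-power, we obtain a finite map $\phi\colon Z\to\PP^1$ with $\phi p_1=\phi p_2$ on each component of $R$ that is not mapped to a point.

Let $t\in\PP^1(k)$ be general. The ratio $\deg\phi/\deg N$ is the same on any two components of $Z$ joined by an edge. So a power of $N$ has a section $\sigma$ whose divisor is locally a multiple of $\phi^*t$, with the same multiple on such components. On each component of $R$, the sections $p_1^*\sigma$ and $p_2^*\sigma$ are nonzero and have the same divisor. They therefore differ by a root of unity. Thus a power of $g^*\sigma$ takes equal values at points with the same image in $S$. Functions with this property form a finite $\OO_S$-algebra whose spectrum is universally homeomorphic to $S$, so a further power descends to $S$. Varying $t$ proves the proposition.
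\end{proof}

\begin{theorem}\label{big}
In the setting of Theorem \ref{main}, if $L$ is big and $L|_{\Supp\Delta^{>1}}$ is semiample, then $L$ is semiample.
\end{theorem}
\begin{proof}
Let $S$ be the union of the components of $\Delta$ of coefficient one, and let $S'=\Supp\Delta^{>1}$. By Theorem \ref{mnw}(2), applied to $2L$, it suffices to treat $L|_{S\cup S'}$. Write $(K_X+\Delta)|_{\overline S}=K_{\overline S}+\Delta_{\overline S}$ by adjunction. Then $L|_{\overline S}$ is semiample by Theorem \ref{mnw}(1), and $\Delta_{\overline S}\cdot\Gamma_z\le2$ for each vertex $z$.

Call a point of $\Gamma_z$ \emph{special} if its image $y$ lies on $S'$ or has another preimage in $\overline S$. Such a $y$ is a generic point of a curve on $X$. We use \cite[Corollary 2.32, Proposition 4.5]{Kol13}, as in \cite[Proposition 2.2]{MNW}. If $(X,\Delta)$ is log canonical at $y$, then $y\notin S'$, the surface $S$ is nodal at $y$, and $\Delta_{\overline S}$ has coefficient one at both preimages. Otherwise $\Delta_{\overline S}$ has coefficient greater than one at every preimage of $y$.

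In the second case, no curve $\Gamma_z$ through a preimage of $y$ has another special point, so these curves form a finite component of the graph. In all other components, vertices have valence at most two. By Proposition \ref{glue}, $L|_S$ is semiample. Consider a fibre of the associated map over a $\KK$-point which is not a $k$-point. It is connected, so it is a point or the union of the curves of one component of the graph. Hence it meets $S'$ in at most one point, and Theorem \ref{keel}(1) applies.
\end{proof}

\section{Nef dimension at most two}\label{s:small}

We begin with a descent statement of a familiar kind (cf.\ \cite[Section 2.3]{Wit}).

\begin{lemma}\label{descent}
Let $L$ be a nef line bundle on a normal projective threefold $X$ over $k$ with $n(L)\le2$. There are a nef reduction map $f\colon X\dashrightarrow Z$ with $Z$ smooth and a nef $\QQ$-divisor $N$ on $Z$ such that $L\sim_\QQ f^*N$ on the normalized graph of $f$.
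\end{lemma}
\begin{proof}
Numerical equivalence is enough. For $n(L)\le1$, use the Hodge index theorem on a resolution. For $n(L)=2$, flattening gives a normal birational model $f\colon W\to Z$ with $Z$ smooth, whose fibres are connected, one-dimensional and $L$-trivial. Let $A$ and $H$ be ample on $W$ and $Z$. Put $N=f_*(L\cdot A)/d$, where $d$ is the degree of $A$ on the generic fibre.

Let $C\subset Z$ be a curve. On each component of $f^{-1}(C)$, the Hodge index theorem gives $L\equiv bf^*H$ for some $b\ge0$. As the fibres are connected, $b$ does not depend on the component. Then $N\cdot C=(L\cdot A\cdot f^*C)/d=b\,H\cdot C$. So $L\equiv f^*N$ on $f^{-1}(C)$ for every $C$.
\end{proof}

\begin{theorem}\label{small}
In the setting of Theorem \ref{main}, if $n(L)\le2$ and $L|_{\Supp\Delta^{>1}}$ is semiample, then $L$ is semiample.
\end{theorem}
\begin{proof}
Suppose that the divisor $N$ of Lemma \ref{descent} is not semiample. Then $\dim Z=2$, $N^2=0$, and the horizontal coefficients of $\Delta$ are at most one. By Lemma \ref{surface},
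\begin{equation}\label{KN}
K_S\cdot N>0\quad\text{for every normal surface $S$ finite over $Z$.}
\end{equation}

In this proof, a \emph{model} is a smooth threefold $Y$ with a flat projective morphism $f$ onto the complement of a finite subset of $Z$. We enlarge this subset freely. Minimal resolutions and relatively minimal models then exist, by the theory of surfaces over the local rings at the codimension one points of $Z$. On $\Pic(Y)_{\mathbb R}$ put
\[
Q(x,y)=N\cdot f_*(x\cdot y).
\]
This is a limit of positive multiples of the intersection forms of the surfaces $f^{-1}(C)$, for general very ample curves $C$. So it has exactly one positive eigenvalue. Let $B$ be ample on a compactification of $Y$, and let
\[
\cP=\{x: Q(x,x)\ge0,\ Q(x,B)\ge0\}.
\]
This cone is convex and self-dual. Let $\cC$ be the cone generated by $\cP$ and the effective vertical divisors. Both cones are preserved by pullback and, by duality, by pushforward under generically finite morphisms of models. By \eqref{KN}, $f^*K_Z\in\cP$ and $Q(f^*K_Z,B)>0$.

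\smallskip\noindent\textbf{Step 1.} \emph{If $Y$ is the minimal resolution of the normalized graph of $X\dashrightarrow Z$, then $-K_Y\in\cC$.}

Write $K_Y+\Delta_Y$ for the pullback of $K_X+\Delta$. A divisor on the graph which is exceptional over $X$ is vertical and lies over an $N$-trivial curve. Divisors over such curves lie in $\ker Q$, as does $f^*N$. Away from them $\Delta_Y$ is effective, by minimality. So modulo $\ker Q$, the class $-K_Y$ is the sum of a nef class and an effective divisor with horizontal coefficients at most one. Let $S$ be a horizontal component, of coefficient $a$. Adjunction and \eqref{KN} give $Q(K_Y+aS,S)\le0<Q(K_Y+S,S)$. Hence $Q(S,S)>0$ and $S\in\cP$.

\smallskip\noindent\textbf{Step 2.} \emph{If $Y$ is any model with $f_*\OO_Y=\OO$ and $K_Y$ of negative degree on the generic fibre, then $-K_Y\notin\cC$.}

We may assume that $Y$ is relatively minimal. The fibres over codimension one points are then irreducible, and they are reduced because $\chi(\OO)=1$. So $\cC=\cP$, and these fibres are conics \cite[Lemma 10.6]{Kol13}. Thus $Y\subset\PP(\cE)$ is given by a map $v\colon\cM\to S^2\cE$, where $\cM$ is a line bundle and $\rk\cE=3$. Put $\mathfrak d=2c_1(\cE)-3c_1(\cM)$. Adjunction gives
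\[
f_*(K_Y^2)=-4K_Z-\mathfrak d.
\]
If the generic fibre is smooth, the half-discriminant of $v$ shows that $\mathfrak d$ is effective.

Otherwise the generic fibre is a regular conic which is not smooth. Then $p=2$ and $v=\sum a_ix_i^2$ takes values in $F^*\cE\subset S^2\cE$. In local coordinates on $Z$, the expression $(v\wedge\partial_1v\wedge\partial_2v)\,dt_1\wedge dt_2$ defines a global section of $\mathfrak d+K_Z$. If it vanished, the three diagonal forms would have a common zero in each fibre, and $Y$ would be singular. So $\mathfrak d+K_Z$ is effective. In both cases $Q(K_Y,K_Y)\le-3K_Z\cdot N<0$.

\smallskip\noindent\textbf{Step 3.} Let $Y$ be as in Step 1. By Step 2, $K_Y$ has degree zero on the generic fibre.

Suppose that this fibre is smooth. For a general very ample curve $C$, let $T$ be the minimal resolution of the normalization of $f^{-1}(C)$. Then $K_{Y/Z}|_T-K_{T/C}$ is effective. The divisor $K_{T/C}$ is pseudo-effective, by the canonical bundle formula and the inequality $\chi(\OO_T)\ge0$ for elliptic surfaces \cite{BM}. So $Q(K_Y,B)\ge Q(f^*K_Z,B)>0$, contrary to Step 1.

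Suppose that the generic fibre is not smooth. As in \cite{PW}, we use the foliation $\cF=\cN^\perp$, where $\cN\subset\Omega_Y$ is the saturation of the image of $f^*\Omega_Z$. We claim that $c_1(\cN)$ lies in $\cC$ and has positive degree on the generic fibre. Since $k(Z)$ is algebraically closed in $k(Y)$, we have
\begin{equation}\label{pth}
k(Z)\cap k(Y)^p=k(Z)^p.
\end{equation}
In particular $\cN\ne0$. If $\rk\cN=2$, then $c_1(\cN)-f^*K_Z$ is the effective divisor along which $df$ drops rank. It has a horizontal component, and the claim follows.

If $\rk\cN=1$, we get a rational map $\theta\colon Y\dashrightarrow\PP(\Omega_Z)$ over $Z$. On the model $\PP(\Omega_Z)$ we have $Q(\OO(1),\OO(1))=K_Z\cdot N>0$, so $\OO(1)\in\cP$. The difference $c_1(\cN)-\theta^*\OO(1)$ is effective. Every effective divisor on $Y$ lies in $\cC$, by the argument of Step 1, which also applies with $a=0$. So the claim holds if $\theta$ is dominant. If it is not, some rational form $\omega\ne0$ on $Z$ pulls back to zero. Choose $b\in k(Z)\setminus k(Z)^p$ and a derivation $\partial$ of $k(Y)$ with $\partial b=1$ and $\partial^p=0$. The forms $db,\omega$ are a basis of $\Omega_{k(Z)}$. So for $a\in k(Z)$ we have $\partial a\in k(Z)$ and $da=(\partial a)\,db$ on $Y$. The kernel of $\partial$ in $k(Z)$ is then a subfield of index $p$ contained in $k(Y)^p$, contrary to \eqref{pth}. This proves the claim.

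By \eqref{foliation}, $-\pi^*K_{Y/\cF}=-pK_Y+(p-1)c_1(\cN)$. This class lies in $\cC$ and has positive degree on the generic fibre. Let $Y'$ be the minimal resolution of $Y/\cF$. Then $-K_{Y'}$ is the pullback of $-K_{Y/\cF}$ plus an effective vertical divisor. Passing through a model dominating $Y$ and $Y'$, we get $-K_{Y'}\in\cC$. This contradicts Step 2.
\end{proof}

\section{Reduction to a semistable cotangent bundle}\label{s:model}

\emph{In Sections \ref{s:model}--\ref{s:one}, $(X,\Delta)$ and $L$ are as in Theorem \ref{main}, and we suppose that $n(L)=3$ and $\nu:=\nu(L)\in\{1,2\}$.} The coefficients of $\Delta$ will play no role. We replace $L$ by a multiple when convenient.

\begin{proposition}\label{model}
There is a smooth projective threefold $Y$ birational to $X$, with a nef line bundle $L$ agreeing with the given one on a common resolution, such that $K_Y\cdot L\equiv cL^2$ for some $c\in\QQ$.
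\end{proposition}
\begin{proof}
Start with any smooth $Y$ carrying $L$ in this sense, and put $Q(x,y)=L\cdot x\cdot y$. The divisor $P=K_Y+7L$ is pseudo-effective. Indeed, otherwise it is negative on a covering family of curves \cite[Theorem 2.22]{FL}, and Theorem \ref{bb} gives an $L$-trivial curve through a generic point.

Let $A_X$ be ample on $X$ and put $\gamma=L^\nu\cdot A_X^{2-\nu}$. On a common resolution $W$,
\[
0\le P\cdot\gamma=K_Y\cdot\gamma\le K_W\cdot\gamma=K_X\cdot\gamma\le L\cdot\gamma=0.
\]
By the Hodge index theorem, either $K_Y\cdot L\equiv cL^2$ or $Q(P,P)<0$. In the second case we will construct another $Y$ on which $Q$ has smaller rank. This proves the proposition.

The positive part of the divisorial Zariski decomposition of $P$ (see \cite{CHMS}) is a limit of movable classes, so it pairs nonnegatively with pseudo-effective classes under $Q$. Hence some component $S$ of the negative part has $Q(P,S)<0$ and $Q(S,S)<0$. From $P\cdot L^2=0$ we get $S\cdot L^2=0$ and $Q(K_Y,S)<0$. By adjunction and Lemma \ref{surface}, $L$ defines a fibration of $\overline S$ over a curve. Its general fibre $\Gamma$ has $K_Y\cdot\Gamma<0$ and $S\cdot\Gamma<0$. By adjunction again, $\Gamma\cong\PP^1$, $S\cdot\Gamma=-1$, and $\Gamma$ misses the conductor. So $L|_S$ is semiample by Theorem \ref{keel}(2).

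By Fujita vanishing, choose $A$ such that $A+tL$ is very ample without higher cohomology for all $t\ge0$. Put $l=A\cdot\Gamma$. As $t\to\infty$, the numbers $h^1(S,A+jS+tL)$ with $1\le j<l$ stay bounded, and so does $h^1(Y,A+(l-1)S+tL)$. On the other hand, $h^0(S,A+lS+tL)$ is unbounded. For suitable $t$, the system $|A+lS+tL|$ therefore embeds $Y\setminus S$, maps $S$ onto a curve and contracts $\Gamma$. Its base locus lies in finitely many fibres of $S$, so it is $L$-trivial.

Resolve this map by $W\to Y$, an isomorphism outside the base locus, and let $\psi\colon W\to X'$ be the Stein factorization. The fibre of $\psi$ over the generic point of $\psi(S)$ is connected, so it is the generic fibre of $S$. This is an exceptional curve of the first kind, so $X'$ is regular at that point \cite[Theorem 27.1]{Lip}. The line bundle $L$ is torsion on this fibre, on the exceptional locus of $W\to Y$, and on each closed fibre of $\psi$. So it is torsion on all fibres of $\psi$. In characteristic $p$, a line bundle which is semiample on the fibres over all scheme-theoretic points is relatively semiample \cite[Theorem 1.1]{CT}. Hence a multiple of $L$ descends to $X'$.

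The singular locus of $X'$ is $L$-trivial. Let $Y'\to X'$ be a resolution which is an isomorphism elsewhere. There is a common resolution of $Y$ and $Y'$ whose exceptional divisors over $Y$ are $L$-trivial, so $Q$ has the same rank on it as on $Y$. Classes from $Y'$ are $Q$-orthogonal to $S$, and $Q(S,S)<0$. So the rank on $Y'$ is smaller.
\end{proof}

Fix such a $Y$. Fix a very ample $A$ such that $\Omega_Y$ is a subbundle of a sum of copies of $\OO(A)$, and put
\[
\alpha=L^\nu\cdot A^{2-\nu}.
\]
Then $L\cdot\alpha=K_Y\cdot\alpha=0$ and $K_Y^2\cdot L=0$. The next lemma is a variant of generic semipositivity, with the usual proof (cf.\ \cite{Lan15}).

\begin{lemma}\label{ss}
The bundle $\Omega_Y$ is strongly $\alpha$-semistable, and $c_2(Y)\cdot L\ge0$.
\end{lemma}
\begin{proof}
By Cartier descent, a saturated subsheaf $\cS\subset F^*\cW$ with quotient $\cQ$ either descends to $\cW$ or admits a nonzero map $\cS\otimes\cQ^*\to\Omega_Y$.

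Suppose that $T_Y$ has a maximal destabilizing subsheaf $\cF$ of slope $\mu>0$. If $\rk\cF=1$, slopes show that the $p$-th power map $F^*\cF\to T_Y/\cF$ vanishes. If $\rk\cF=2$, then $T_Y/\cF$ has slope $-2\mu$, so the bracket $\wedge^2\cF\to T_Y/\cF$ vanishes. The $p$-th power map vanishes too. Otherwise the slopes of its kernel and image would differ by more than $2\mu=\mu_{\max}(\Omega_Y)$, so the kernel would descend and destabilize $\cF$.

Now apply Theorem \ref{bb} on $Y/\cF$ to general complete intersections of multiples of $A+mL$. By \eqref{foliation}, the bound tends to zero as $m\to\infty$. We obtain an $L$-trivial curve through a generic point, which is impossible. So $\Omega_Y$ is semistable.

Let $e$ be minimal with $F^{e*}\Omega_Y$ unstable, and let $\cS$ be its maximal destabilizing subsheaf, with quotient $\cQ$. One of $\cS,\cQ$ has rank one, so all quotients of $\cS\otimes\cQ^*$ of positive rank have positive slope. This contradicts Cartier descent. The last assertion follows from Theorem \ref{langer}(1).
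\end{proof}

For $m\ge1$ put $H=A+mL$ and $h=(H^3)^{1/3}$, so that $h$ has order $m^{\nu/3}$. Expanding $H^2$ and using Lemma \ref{ss}, we get $\mu^\infty_{H^2}(\Omega_Y)\le O(m^{\nu-1})$. Applying Theorem \ref{langer}(2) and (3) repeatedly, we find $C_0$ such that
\begin{equation}\label{slope}
\mu^\infty_{H^2}(F^e_*\cM)\le p^{-e}\,\cM\cdot H^2+C_0h^3/m
\end{equation}
for all $m$, all $e$, and all line bundles $\cM$.

\section{Nonvanishing}\label{s:nonvan}

\begin{theorem}\label{nonvan}
There are an effective divisor $D$ on $Y$ and $c>0$ such that $D\cdot L^{\nu-1}\equiv cL^\nu$.
\end{theorem}

The use of a $\PP^1$-bundle over a self-product, together with a drop in the rank of a Frobenius evaluation map along the diagonal, comes from \cite{OA1,OA2}. Those papers find subvarieties of small degree in characteristic zero, by the moving point method of \cite{EKL}. We work over four copies of $Y$ and use degeneracy loci, which requires no differentiation.

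By specialization, it is enough to find $D$ over $\KK$. Put $Q'(x,y)=x\cdot y\cdot L^{\nu-1}\cdot A^{2-\nu}$. The Hodge index theorem gives
\begin{equation}\label{hodge}
x\cdot\alpha=0,\quad Q'(x,x)\ge0\quad\Longrightarrow\quad x\in\mathbb RL+\ker Q'.
\end{equation}
A prime divisor $S$ through a generic point has a conjugate different from itself, so $Q'(S,S)\ge0$. If $S\cdot\alpha=0$, we can take $D=S$, since $S$ is not $L$-trivial. So we may assume that $S\cdot\alpha\ge1$, and hence $S\cdot H^2\ge m^\nu$, for all such $S$. Curves through a generic point have $H$-degree at least $m$. Thus
\begin{equation}\label{large}
h^{-d}\,H^d\cdot V\to\infty\quad\text{as }m\to\infty,
\end{equation}
uniformly over subvarieties $V$ of dimension $d\in\{1,2\}$ through a generic point.

\begin{lemma}\label{degeneracy}
Let $z$ be a smooth point of a projective variety $Z$ of dimension $n$. Let $\Phi\colon\cV\to\cE$ be a map of vector bundles and $\cV'\to\cE$ a surjection. Let $B$ be a Cartier divisor such that $\cV(B)$ and $\cV'(B)$ are sums of nef line bundles. Put $N=c_1(\cE(B))$ and $\Sigma_t=\{\rk\Phi\le t\}$ for $t\in\mathbb R$.

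Suppose that $z\in\Sigma_t$ and $\Sigma_{t+n\delta}\ne Z$, with $\delta>0$. Then there is a subvariety $V\subset\Sigma_{t+n\delta}$ through $z$, of codimension $c\ge1$, such that $\dim V\ge\dim_z\Sigma_t$ and
\[
\delta^c\,V\cdot P^{n-c}\le N^c\cdot P^{n-c}\quad\text{for every nef class }P.
\]
\end{lemma}
\begin{proof}
The $n+1$ numbers $\dim_z\Sigma_{t+i\delta}$, $0\le i\le n$, lie in $[0,n-1]$. So two consecutive loci $\Sigma_{t'}\subset\Sigma_{t'+\delta}$ share a component $V\ni z$ of dimension at least $\dim_z\Sigma_t$. Let $\mathfrak a$ be the ideal of minors of size $j=\lfloor t'+\delta\rfloor+1$. It defines $\Sigma_{t'+\delta}$ and has order at least $\delta$ along $V$.

The sheaf $\mathfrak a(N)$ is the image of $\wedge^j(\cV(B))\otimes\wedge^{\rk\cE-j}(\cV'(B))$, a sum of nef line bundles. By Fujita vanishing there is an ample $A'$ such that $\mathfrak a^l(lN+A')$ is globally generated for all $l$. Intersect $c$ general sections, discarding at each step the components not containing $V$. The result contains $V$ with multiplicity at least $(l\delta)^c$. Since $N$ is nef, $(l\delta)^c\,V\cdot P^{n-c}\le(lN+A')^c\cdot P^{n-c}$. Let $l\to\infty$.
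\end{proof}

\begin{lemma}\label{independent}
The following holds for $m\gg0$. If $\cW$ is a vector bundle on $Y$ with $\mu_{H^2}^\infty(\cW)\le h^2/64$, then any subspace $U\subset H^0(\cW)$ generates a subsheaf of rank at least $\frac{15}{16}\dim U$.
\end{lemma}
\begin{proof}
We work over $\KK$, which does not change maximal slopes. Let $\cG$ be the subsheaf generated by $U$, of rank $\rho$. Choose a generic point $z$ at which $\cG$ is a subbundle. The sections vanishing at $z$ form a subspace $U'$ of codimension $\rho$. Let $\rho'$ be the rank of the subsheaf it generates. It suffices to prove $\rho'\le\rho/16$, since iteration then gives $\dim U\le\rho\sum_{i\ge0}16^{-i}$.

Assume $\rho'>0$. On a modification of $Y$ which is an isomorphism near $z$, the pullback of $\cG$ modulo torsion is a globally generated bundle $\cE$. Its determinant $N$ has $N\cdot H^2\le\rho h^2/64$. Apply Lemma \ref{degeneracy} to $U'\otimes\OO\to\cE$ with $B=0$, $t=0$ and $\delta=\rho'/4$. By \eqref{large} and \eqref{KT},
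\[
\delta^ch^{3-c}\le\delta^c\,V\cdot H^{3-c}\le(\rho/64)^ch^{3-c}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonvan}]
We choose large integers $n$, $m$ and $q=p^e$, in this order. Put
\[
s=2^n,\quad\eta_1=\tfrac1{200},\quad\eta_2=s^{-1/4},\quad l_j=\lfloor\eta_jq/h\rfloor,\quad E_j=F^e_*\OO(l_jH).
\]

\smallskip\noindent\textbf{Step 1.} \emph{Ranks on the diagonal.}
Note that $h/m\to0$ and $L\cdot H^2\le h^3/m$. So by \eqref{slope}, Lemma \ref{independent} applies to $E_1\otimes E_2$ and to $E_j(iL)$ for $|i|\le s$. For these $i$, the divisor $\frac12l_jH+qiL$ is nef. By Riemann--Roch and Fujita vanishing,
\[
h^0(E_j(iL))=h^0(l_jH+qiL)\ge\eta_j^3q^3/50.
\]
Hence the sections of $E_j(iL)$ generate a subsheaf of rank at least $\eta_j^3q^3/60$.

Put $W_i=H^0(E_1(iL))\otimes H^0(E_2(-iL))$. For $I\subset\{1,\dots,s\}$, let $U_I$ be the image of $\bigoplus_{i\in I}W_i$ in $H^0(E_1\otimes E_2)$, and let $\rho(I)$ be the rank of the subsheaf it generates. Then $\rho(I)\le q^6$ and $\rho(\{i\})\ge\eta_1^32^{-3n/4}q^6/3600$. Since $7/4>2^{3/4}$ and $n$ is large, some dyadic interval $I$, with lower and upper halves $I'$ and $I''$, satisfies $\rho(I)<\frac78R$, where $R=\rho(I')+\rho(I'')$. By Lemma \ref{independent},
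\begin{equation}\label{drop}
\dim U_I\le\tfrac{14}{15}R.
\end{equation}

Let $E_1'\subset E_1$ and $E_2'\subset E_2$ be generated by the images of all maps $\OO(-iL)\to E_1$ and $\OO(iL)\to E_2$, respectively, with $i\in I$. For subspaces $P_i$ and $P_i'$ of two vector spaces, $\dim\sum P_i\otimes P'_i\ge\min\dim P_i\cdot\dim\sum P'_i$. Hence $R\ge\rho(I)\ge\eta_1^3q^3\rk E_2'/60$. So
\begin{equation}\label{rank}
2\rk E_1'\cdot\rk E_2'\le C_1R,\qquad C_1=120\eta_1^{-3}.
\end{equation}
Take a modification $\widetilde Y\to Y$ over $k$ on which the $E'_j$, modulo torsion, become vector bundles $\widetilde E_j$. The classes $N_j=c_1(\widetilde E_j)/(2\rk\widetilde E_j)+sL$ are nef. By \eqref{slope}, for large $m$,
\begin{equation}\label{Nj}
(N_j+4sL)\cdot H^2\le\eta_jh^2.
\end{equation}

\smallskip\noindent\textbf{Step 2.} \emph{A degeneracy locus.}
Let $(x_0,y_0,x_1,y_1)$ be the coordinates on $\widetilde Y^4$. We indicate pullbacks by subscripts. Let
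\[
\cB=\PP\bigl(\OO(L_{x_0}-L_{y_0})\oplus\OO(L_{x_1}-L_{y_1})\bigr)\to\widetilde Y^4,
\]
with tautological class $\xi$. It has disjoint sections $T_j=\{z_j=0\}\sim\xi-L_{x_j}+L_{y_j}$. Let $\Lambda$ be the sum of the four pullbacks of $L$, and put $\zeta=\xi+\Lambda$. The classes $\zeta$ and $\zeta-T_j$ are nef. From $T_0\cdot T_1=0$ we get
\begin{equation}\label{zeta}
\zeta^2\le3\,\zeta\cdot\Lambda\quad\text{against any product of nef classes.}
\end{equation}
Put $\cE=(\widetilde E_{1,x_0}\otimes\widetilde E_{2,y_0})\oplus(\widetilde E_{1,x_1}\otimes\widetilde E_{2,y_1})$ and define
\[
\Phi\colon\bigoplus_{i\in I}W_i\otimes\OO(-i\xi)\to\cE,\qquad W_i\ni w\mapsto\bigl(z_0^i\,w(x_0,y_0),\ z_1^i\,w(x_1,y_1)\bigr).
\]
The positivity hypotheses of Lemma \ref{degeneracy} hold with $B=s(\zeta+\Lambda)$, and
\[
N=\rk\cE\cdot\bigl(N_{1,x_0}+N_{2,y_0}+N_{1,x_1}+N_{2,y_1}+s\zeta\bigr).
\]

Let $\Theta=\{x_0=y_0,\ x_1=y_1,\ z_0=z_1\}\cong\widetilde Y^2$, and let $\theta$ be a generic point of $\Theta$. At $\theta$ the map $\Phi$ factors through $U_I$, so its rank is at most $\frac{14}{15}R$ by \eqref{drop}.

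At a general point of the fibre $\ell\cong\PP^1$ through $\theta$, the rank is at least $R$. To see this, put $z_0=1$, $z_1=\tau$ and $i_0=\min I''$. Divide the second block of rows by $\tau^{i_0}$, and the columns from $W_i$, $i\in I''$, by $\tau^{i-i_0}$. At $\tau=\infty$ the matrix becomes block triangular, with diagonal blocks of ranks $\rho(I')$ and $\rho(I'')$.

Let $\cB_1$ and $\cB_2$ be the seven-dimensional fibres through $\theta$ of the projections $(x_0,x_1)$ and $(y_0,x_1)$, respectively. Both contain $\ell$. The loci $\Sigma_t\subset\cB$ are defined over $k$, and both projections send $\theta$ to a generic point of $\widetilde Y^2$. So whenever $\theta\in\Sigma_t$,
\begin{equation}\label{slices}
\dim_\theta(\Sigma_t\cap\cB_1)=\dim_\theta\Sigma_t-6=\dim_\theta(\Sigma_t\cap\cB_2).
\end{equation}

Put $\delta=R/300$ and $t_1=\frac{14}{15}R+7\delta$, so that $t_1+7\delta<R$. By \eqref{KT} and \eqref{rank}--\eqref{zeta},
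\[
N^7\cdot\cB_1\le(C_1R)^7\cdot7s\cdot\tbinom63\eta_2^6=140\,(C_1R)^7s^{-1/2}<\delta^7,
\]
as $n$ is large. So the subvariety given by Lemma \ref{degeneracy} on $\cB_1$, with $t=\frac{14}{15}R$, is not a point. By \eqref{slices}, $\dim_\theta(\Sigma_{t_1}\cap\cB_2)>0$.

Now apply Lemma \ref{degeneracy} on $\cB_2$ with $t=t_1$. We get a subvariety $V\subset\cB_2$ through $\theta$, of dimension $d>0$, which does not contain $\ell$. By the same estimates,
\begin{equation}\label{bounded}
V\cdot\bigl(\zeta+(H_{x_0}+H_{y_1})/h\bigr)^d\le C_2,
\end{equation}
where $C_2$ depends on $s$ but not on $m$ or $q$.

\smallskip\noindent\textbf{Step 3.} \emph{The divisor.}
The map $(x_0,y_1)\colon V\to Y^2$ is generically finite onto its image, since its fibre at $\theta$ is finite near $\theta$. Choose one of the two projections whose image has dimension $d_1>0$. This image contains a generic point of $Y$. So does the image of a very general fibre under the other projection. By \eqref{large} and \eqref{bounded}, for large $m$ we have $d_1=3$ and $d\in\{3,6\}$.

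Let $V'=V$ if $d=3$, and let $V'$ be a component of a very general fibre if $d=6$. One of the projections $\pi\colon V'\to Y$ is generically finite and surjective, and $\zeta\cdot\pi^*H^2\cdot V'\le C_2h^2$. As $V'\not\subset T_0\cup T_1$, the divisors $G_j=\pi_*(T_j|_{V'})$ are effective and integral. They satisfy
\[
m^\nu\,G_j\cdot\alpha\le G_j\cdot H^2\le C_2h^2.
\]
Since $h^2=o(m^\nu)$, we get $G_j\cdot\alpha=0$ for large $m$.

On $\cB_2$ we have $T_1-T_0\sim L_{x_0}+L_{y_1}$. Hence $G_1-G_0\sim(\deg\pi)L+P$, where $P$ is the pushforward of a nef class. Then $P$ is a limit of movable classes, so $Q'(P,P)\ge0$. Also $P\cdot\alpha=0$. By \eqref{hodge}, $G_1-G_0$ is a positive multiple of $L$ modulo $\ker Q'$. After cancelling common components, $Q'(G_1,G_1)=Q'(G_0,G_1)\ge0$ and $Q'(G_1,A)>0$. By \eqref{hodge} again, we can take $D=G_1$.
\end{proof}

\section{Numerical dimension two}\label{s:two}

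We will use the following observation here and in the next section.

\begin{remark}\label{nested}
Let $n_1\mid n_2\mid\cdots$ be positive integers. Fix $t_1\ge1$ and put $t_{i+1}=t_i+n_{2t_i}$. For any $a$, any $l$ and either choice of sign, there are arbitrarily large $m$ with $m\pm t_i\equiv a\pmod{n_{2t_i}}$ for all $i\le l$. Indeed, the congruence for $i=l$ implies the others.
\end{remark}

\begin{lemma}\label{onD}
Suppose $\nu=2$. If $D=\sum d_iD_i$ is effective and $D\cdot L\equiv cL^2$, then $L|_D$ is semiample.
\end{lemma}
\begin{proof}
We have $L^2\cdot D_i=0$, hence $K_Y\cdot L\cdot D_i=D\cdot L\cdot D_i=0$ and $L\cdot D_i^2\le0$. Write $(K_Y+D_i)|_{\overline D_i}=K_{\overline D_i}+C_i$, where $C_i$ is the conductor. By Lemma \ref{surface}, $L|_{\overline D_i}$ is semiample.

Give a vertex $z$ of the graph of $(D_{\rm red},L)$ the weight $d(z)=d_i$ if $\Gamma_z\subset\overline D_i$. Since $K_Y\cdot\Gamma_z=D\cdot\Gamma_z=0$ and $K_{\overline D_i}\cdot\Gamma_z\ge-2$,
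\[
d_i\,C_i\cdot\Gamma_z+\sum_{j\ne i}d_j\,D_j\cdot\Gamma_z\le2d_i.
\]
A neighbour $z'$ gives another formal branch of $D$ through a point of $\Gamma_z$, and this branch contributes at least $d(z')$ to the left side. So the weights of the neighbours of $z$ add up to at most $2d(z)$. By the Perron--Frobenius theorem, a finite connected subgraph of an infinite component has spectral radius less than two. It is therefore a Dynkin diagram of type $A$, $D$ or $E$, so a tree with at most three leaves. Proposition \ref{glue} applies.
\end{proof}

\begin{theorem}\label{two}
The case $\nu=2$ does not occur.
\end{theorem}
\begin{proof}
We first show that $h^0(Y,mL)$ is unbounded, by Kawamata's Riemann--Roch argument \cite{Kaw} (see also \cite{Xu}). For any divisor $G$, the numbers $h^2(G+mL)$ and $h^3(G+mL)$ are bounded in $m\ge0$. Indeed, by Fujita vanishing they are at most $h^1$ and $h^2$ of $(G+T+mL)|_T$, for a sufficiently ample smooth surface $T$, and $L|_T$ is big and semiample.

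Take $D$ from Theorem \ref{nonvan}. By Lemma \ref{onD}, $h^0(D,mL)$ is unbounded, while $\chi(D,mL)$ is constant by Riemann--Roch. So $h^1(D,mL)$ is unbounded, and hence so is $h^1(Y,mL)$. By Lemma \ref{ss},
\[
\chi(Y,mL)=\chi(\OO_Y)+\tfrac m{12}\,c_2(Y)\cdot L\ge\chi(\OO_Y).
\]
Thus $h^0(Y,mL)$ is unbounded.

Replacing $L$ by a multiple, take a pencil in $|L|$ and resolve it to a morphism $W\to\PP^1$ with $W$ smooth. Its fibre class $G$ has $L^2\cdot G=L\cdot G^2=0$. So $L\cdot G$ is proportional to $L^2$, and $K_W\cdot L\cdot G=0$. Let $S$ be the generic fibre, a regular surface over $k(\PP^1)$, and let $C\subset S$ be the restriction of a member of $|L|$. Then $C$ is nef, $C^2=K_S\cdot C=0$, and $\OO_C(C)$ is torsion by Lemma \ref{onD}. Since $n(L)=3$, we have $C\ne0$ and no multiple of $C$ moves. By Riemann--Roch, $h^0(jC)$ and $h^1(jC)$ are bounded for $j\ge0$. Hence $h^0\bigl(\OO((m+t)C)/\OO(mC)\bigr)$ is bounded for $m,t\ge0$.

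The order $n_j$ of $\OO_{jC}(C)$ is finite, because we are in characteristic $p$. With $m$ and $t_i$ as in Remark \ref{nested}, each $\OO((m+t_i)C)/\OO(mC)$ with $i\le l$ is a trivial line bundle on $t_iC$. Their generators give $l$ independent sections of $\OO((m+t_l)C)/\OO(mC)$. As $l$ is arbitrary, this is a contradiction.
\end{proof}

\section{Numerical dimension one}\label{s:one}

\begin{theorem}\label{one}
The case $\nu=1$ does not occur.
\end{theorem}

Suppose $\nu=1$, so that $L^2\equiv K_Y\cdot L\equiv0$. By Theorem \ref{nonvan}, some effective $D$ is numerically a positive multiple of $L$. By the Hodge index theorem, so is each connected component of $D$. We may thus assume that $D=\sum d_iD_i$ is connected and $\gcd(d_i)=1$. We rescale so that $\alpha=D\cdot A$.

As in \cite{Tot} and \cite{BWX}, we study $\OO(D)$ on the thickenings of $D$. We will prove a vanishing theorem for $H^1$ on the punctured formal neighbourhood of $D$. It forces $F^e_*\OO(A)$ to have a direct summand there whose degree is impossible.

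\subsection{Sheaves on the formal neighbourhood}
Let $\fY$ be the completion of $Y$ along $D$. A \emph{lattice} is a coherent sheaf $\cF$ on $\fY$ on which local equations of $D$ act injectively. An \emph{isogeny} is an injection of lattices whose cokernel is killed by a power of $\OO(-D)$. Put
\[
\cF[a,b]=\cF(-aD)/\cF(-bD)\quad(a\le b),\qquad\cF_\circ=\varinjlim_a\cF(aD).
\]
Let $n_j$ be the order of $\OO_{jD}(D)$. It is finite because $D|_D\equiv0$. The filtered sheaf $\cF[a,a+j]$ depends only on $a$ modulo $n_j$.

We have $\ch_1(\cF|_D)=\rk\cF\cdot D$, and we put $\deg\cF=\ch_2(\cF|_D)\cdot A\in\frac12\ZZ$. For a vector bundle on $Y$ this is $c_1\cdot\alpha$. Rank, degree and $\chi(\cF|_D)$ are additive. For an isogeny with cokernel $\mathcal T$ and $b-a$ large, the induced map on $\cF[a,b]$ has twists of $\mathcal T$ as kernel and cokernel. So these three invariants are preserved by isogenies, and $h^i(\cF[a,b])$ changes by a bounded amount.

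Call $\cF$ \emph{bounded} if the nondecreasing sequence $h^0(\cF[-m,0])$ is bounded. The same then holds for $h^0(\cF[-m,b])$, for any fixed $b$.

\begin{lemma}\label{global}
Let $\cV$ be a strongly $\alpha$-semistable vector bundle on $Y$ of slope $\mu$.
\begin{enumerate}
\item If $\mu=0$, then $\cV|_\fY$ is bounded.
\item Every quotient lattice $\cF$ of $\cV|_\fY$ has $\deg\cF\ge\mu\rk\cF$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $h^0(\cV(mD))\le\rk\cV$. Otherwise the determinant of the subsheaf generated by global sections would move. It has $\alpha$-degree at most zero, so an $L$-trivial surface would pass through a generic point. Hence $h^0(\cV[-m,0])\le\rk\cV+h^1(\cV)$.

(2) The sheaf $\cV_m=\ker(\cV\to\cF[0,m])$ is strongly $\alpha$-semistable, because $D_i\cdot\alpha=0$. Numerically $\ch(\cV_m)=\ch(\cV)-m\ch(\cF|_D)$. By Theorem \ref{langer}(1), for all $m$,
\[
0\le\disc(\cV_m)\cdot A=\disc(\cV)\cdot A+2m\rk\cV\cdot(\deg\cF-\mu\rk\cF).\qedhere
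\]
\end{proof}

As $\OO$ is bounded, $n_j\mid j$ holds for only finitely many $j$. So $n_j\to\infty$. Pulling back by Frobenius shows that $n_{pj}\mid pn_j$. Let $u_0<u_1<\cdots$ be the integers $u$ with $n_{u+1}\ne n_u$, and put $N_e=n_{u_e}$. Then
\begin{equation}\label{jumps}
n_{u_e+1}=N_{e+1}=pN_e,\qquad u_{e+1}\ge pu_e,\qquad u_e<N_e\ \text{ for }e\gg0.
\end{equation}

The filtration of $\cF_\circ$ by the $\cF(-aD)$ has a spectral sequence \cite[XV.7]{CE}. We index it by filtration level $a$ and total degree $i\in\{0,1,2\}$:
\begin{gather*}
E_r^{a,i}(\cF)=\im\bigl(H^i(\cF[a,a+r])\to H^i(\cF[a-r+1,a+1])\bigr),\\
d_r\colon E_r^{a,i}\to E_r^{a+r,i+1}.
\end{gather*}
The terms are finite-dimensional, so each stabilizes to a value $E_\infty^{a,i}$. The term $E_r^{a,i}$ depends only on $a$ modulo $n_{2r}$. Let $\epsilon_r^i$ be the mean of $\dim E_r^{a,i}$ over $a$. Passing from one page to the next does not change the alternating sum of these means, so
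\begin{equation}\label{mean}
\epsilon_r^0-\epsilon_r^1+\epsilon_r^2=\chi(\cF|_D).
\end{equation}

\begin{lemma}\label{separated}
Let $\cF$ be bounded. A nonzero class in $H^1(\cF_\circ)$ has nonzero image in $\varinjlim_mH^1(\cF[-m,w])$ for some $w$. Consequently $h^1(\cF_\circ)\le\sum_a\dim E_\infty^{a,1}(\cF)$.
\end{lemma}
\begin{proof}
After twisting, the class comes from $\gamma\in H^1(\fY,\cF)$. Choose $m_0$ such that $H^0(\cF[-m,0])$ is constant for $m\ge m_0$. Then the kernel of $H^1(\cF[0,w])\to H^1(\cF[-m,w])$ is constant for $m\ge m_0$. Since $H^1(\fY,\cF(m_0D))=\varprojlim_wH^1(\cF[-m_0,w])$, the image of $\gamma$ lies outside this kernel for some $w$. So the induced filtration of $H^1(\cF_\circ)$ is separated. It is exhaustive, and its graded pieces embed in the $E_\infty^{a,1}$.
\end{proof}

\subsection{Line bundles}
Let $\Pi$ be the group of line bundles on $\fY$ whose restriction to each $jD$ is a power of $\OO_{jD}(D)$. By the Mittag-Leffler property, taking exponents identifies $\Pi$ with the compact group $\varprojlim\ZZ/n_j$. For a line bundle $P$, put $P^\vee=\omega_Y\otimes P^{-1}$. Serre duality on the thickenings gives
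\begin{equation}\label{dual}
H^i(P[a,b])^*\cong H^{2-i}(P^\vee[-b,-a]),\qquad E_r^{a,i}(P)^*\cong E_r^{-a-1,2-i}(P^\vee).
\end{equation}

\begin{lemma}\label{long}
There is an integer $C$ with the following property. Suppose $P\in\Pi$ or $P^\vee\in\Pi$. Then there is a divisor $0\le Z\le CD$, with $Z=0$ if $P\in\Pi$, such that for all $r>C$ and all $b$,
\[
E_r^{b,0}(P)\ne0\quad\Longrightarrow\quad\dim E_r^{b,0}(P)=1\ \text{ and }\ P(-bD-Z)|_{rD-Z}\text{ is trivial.}
\]
\end{lemma}
\begin{proof}
Let $\sigma$ be a section of $P[b,b+r]$ with nonzero image in $P[b,b+1]$. Let $z_i\le rd_i$ be its order along $D_i$, and put $Z=\sum z_iD_i$. Divisors on $Y$ have no embedded points. So $Z\not\ge D$, and $\sigma$ is a section of $P(-bD-Z)|_{rD-Z}$. If $z_i<rd_i$, then $\sigma$ is nonzero on $D_i$, and
\[
(P-Z)\cdot D_i\cdot A\ge0.
\]
This bounds $z_j$ in terms of $z_i$ whenever $D_j$ meets $D_i$. By connectedness, there is a uniform $C$ such that $Z\le CD$ if $r>C$. The inequality then holds for all $i$. Its sum with weights $d_i$ is zero, so equality always holds and $\sigma$ vanishes nowhere.

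By Zariski's lemma and $\gcd(d_i)=1$, these equalities determine $Z$ up to an integral multiple of $D$. The conditions $0\le Z\not\ge D$ then determine it completely, and $Z=0$ if $P\in\Pi$. Finally, a combination of two such sections which vanishes at a point must have zero image in $P[b,b+1]$.
\end{proof}

Let $P\in\Pi$ and $r>C$. By Lemma \ref{long} and \eqref{dual}, $\epsilon_r^0$ and $\epsilon_r^2$ are at most $1/n_{r-C}$. So \eqref{mean} gives $\chi(\OO_D)\le0$. But $\chi(\OO_D)=c_2(Y)\cdot D/12\ge0$ by Lemma \ref{ss}. Therefore
\begin{equation}\label{chi}
c_2(Y)\cdot D=\chi(\OO_D)=0,\qquad\epsilon_r^1(P)=\epsilon_r^0(P)+\epsilon_r^2(P)\le2/n_{r-C}.
\end{equation}

\begin{lemma}\label{dualbounded}
If $P\in\Pi$ is bounded, then $\liminf_mh^1(P[-m,0])<\infty$ and $P^\vee$ is bounded.
\end{lemma}
\begin{proof}
We first show that $\liminf_m h^0(P^\vee[-m,m])<\infty$. For any lattice,
\[
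h^0(\cF[-m,m])=\sum_{-m\le b<m}\dim E_{m-b}^{b,0}(\cF).
\]
So the assertion is clear if some page for $P^\vee$ vanishes in degree zero. Otherwise $P'=P^\vee(-Z)$ lies in $\Pi$ by Lemma \ref{long}, and it suffices to treat $P'$. For $e\gg0$, choose $m\in[N_e,2N_e)$ with $P'(-mD)$ trivial on $u_eD$. The terms with $m-b\le u_e$ add up to at most $h^0(\OO[-u_e,0])$, which is bounded. The other terms vanish unless $b\equiv m\pmod{N_e}$, so they add up to at most four.

By \eqref{dual} and \eqref{chi}, we have
\begin{align*}
h^1(P[-m,0])&=h^0(P[-m,0])+h^0(P^\vee[0,m]),\\
h^0(P^\vee[-m,0])&=h^2(P[0,m])\le h^1(P[-m,0])+h^0(P^\vee[-m,m]).
\end{align*}
Both assertions follow.
\end{proof}

\begin{proposition}\label{algebra}
There is a commutative $\OO_\circ$-algebra $\cR$, which as a module is $\OO_\circ$ or an extension of $\OO_\circ$ by $\OO_\circ$, such that $H^0(\cR)=k$ and $H^1(P\otimes\cR)=0$ for all bounded $P\in\Pi$.
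\end{proposition}
\begin{proof}
By Lemma \ref{long} and $n_j\to\infty$, we have $H^0(\OO_\circ)=k$.

\smallskip\noindent\textbf{Step 1.} Let $P\in\Pi$ be bounded, fix $a_0$, and put $r_e=u_e+C+1$. We claim that for $e\gg0$,
\begin{equation}\label{spread}
\dim E_{r_e}^{a,1}(P)=\dim E_\infty^{a_0,1}(P)\quad\text{whenever }a\equiv a_0\pmod{N_e}.
\end{equation}
We may twist so that $a_0=0$. Fix a large $r$ with $E_r^{0,1}=E_\infty^{0,1}$. If $u_e\ge2r$, then $E_r^{a,1}\cong E_r^{0,1}$. It remains to show that for $r\le t<r_e$ the differentials into and out of $E_t^{a,1}$ vanish.

A nonzero element of $E_t^{a-t,0}(P)$ gives a section of $P[a-t,a-C]$ with nonzero leading term. Since $t-C\le u_e$, this filtered sheaf is isomorphic to $P[-t,-C]$. As $P$ is bounded, there is no such section once $r$ is large, independently of $e$. Similarly $E_t^{a+t,2}(P)^*\cong E_t^{-a-t-1,0}(P^\vee)$ vanishes, since $P^\vee$ is bounded. This proves \eqref{spread}.

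By \eqref{chi} and \eqref{jumps}, $\epsilon^1_{r_e}(P)\le2/(pN_e)$. Applying \eqref{spread} to any finite set of values $a_0$, we obtain
\[
h^1(P_\circ)\le\sum_{a_0}\dim E_\infty^{a_0,1}(P)\le2/p.
\]
So we can take $\cR=\OO_\circ$, unless $p=2$ and $h^1(P_\circ)=1$ for some bounded $P\in\Pi$. Assume that we are in this case.

\smallskip\noindent\textbf{Step 2.} \emph{Every such $P$ is a power of $\OO(D)$.}
Equality holds in the estimate above. So for $e\gg0$, the terms $E_{r_e}^{a,1}(P)$ vanish outside the class $a\equiv a_0\pmod{N_e}$. Put $\kappa=a_0-[P]\in\varprojlim\ZZ/n_j$. Then $E_{r_e}^{a,1}(\OO)=0$ unless $a\equiv\kappa\pmod{N_e}$.

By Lemma \ref{long}, $E_{u_e}^{N_e,0}(\OO)\ne0=E_{u_e+1}^{N_e,0}(\OO)$. Hence $E_{u_e}^{N_e+u_e,1}(\OO)\ne0$. As $u_e\ge r_{e-1}$ for large $e$, we get $u_e\equiv\kappa\pmod{N_{e-1}}$. By \eqref{jumps}, $u_e/N_e$ converges. So the integers $(u_{e+1}-u_e)/N_{e-1}$ converge, and are eventually equal to some $l$. Since $N_e=2N_{e-1}$, the integer $u_e-lN_{e-1}$ is then eventually constant, and it equals $\kappa$. Thus $[P]\in\ZZ$.

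\smallskip\noindent\textbf{Step 3.} We now have $H^1(\OO_\circ)=k\gamma$ with $\gamma\ne0$. We claim that $\gamma\cup\gamma\ne0$. By Lemma \ref{separated}, \eqref{dual} and the Mittag-Leffler property, there are $w$ and $\gamma'\in H^1(\fY,\omega_Y(wD))$ which pairs nontrivially with $\gamma$. The pairing is the cup product followed by the trace maps of the thickenings, and these are compatible with each other. So $\gamma\cup\gamma'\ne0$ in $H^2((\omega_Y)_\circ)$.

The equality in Step 2 also forces $\epsilon^2_{r_e}(P)>0$. So by Lemma \ref{long}, $\omega_Y|_\fY$ is isogenous to an element of $\Pi$. This element is bounded and has nonzero $H^1$ after inverting $D$, so by Step 2 we have $(\omega_Y)_\circ\cong\OO_\circ$. Then $\gamma'$ is a multiple of $\gamma$, which proves the claim.

Frobenius acts on $\gamma$ by a scalar $c$. For a \v Cech cocycle $(\gamma_{ij})$ representing $\gamma$, write $\gamma_{ij}^2-c\gamma_{ij}=g_i-g_j$. The algebras $\OO_\circ[t_i]/(t_i^2-ct_i-g_i)$ glue along $t_i-t_j=\gamma_{ij}$ to an algebra $\cR$. It is an extension of $\OO_\circ$ by $\OO_\circ$ with class $\gamma$. The long exact sequence gives $H^0(\cR)=k$ because $\gamma\ne0$, and $H^1(\cR)=0$ because $\gamma\cup\gamma\ne0$. For bounded $P\in\Pi$ which are not powers of $\OO(D)$, Step 2 gives $H^1(P_\circ)=0$, and so $H^1(P\otimes\cR)=0$.
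\end{proof}

\subsection{Vector bundles}

\begin{proposition}\label{vanishing}
Let $\cV$ be a strongly $\alpha$-semistable vector bundle on $Y$ of slope zero with $\chi(\cV|_D)=0$. Then $H^1(\fY,\cV\otimes\cR)=0$.
\end{proposition}
\begin{proof}
We prove $H^1(\cF\otimes\cR)=0$ for every bounded torsion-free quotient $\cF$ of $\cV|_\fY$ with $\deg\cF=\chi(\cF|_D)=0$. We use induction on the rank.

\smallskip\noindent\textbf{Case 1.} \emph{For every $r$ there is $b_r$ with $E_r^{b_r,0}(\cF)\ne0$.}

A subsequence of the $b_r$ converges to some $P\in\Pi$. For every $j$ there is then a map $P|_{jD}\to\cF|_{jD}$ which is nonzero on $D$. By the Mittag-Leffler property there is a nonzero map $P\to\cF$. It is injective, since $\fY$ is regular and connected. Enlarge $P$ to an isogenous lattice $\cP\subset\cF$ such that $\cF'=\cF/\cP$ is a lattice. Then $\cP$ and $P$ are bounded. By Lemma \ref{dualbounded} and the inequality
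\[
h^0(\cF'[-m,0])\le h^0(\cF[-m,0])+h^1(\cP[-m,0]),
\]
$\cF'$ is bounded. By \eqref{chi}, $\deg\cF'=\chi(\cF'|_D)=0$.

Let $\mathcal T$ be the torsion subsheaf of $\cF'$. Lemma \ref{global}(2), applied to $\cF'/\mathcal T$, gives $\deg\mathcal T\le0$. The sheaf $\mathcal T|_D$ has dimension at most one, so this means that it has finite length. Boundedness then forces $\mathcal T=0$. We conclude by induction and Proposition \ref{algebra}.

\smallskip\noindent\textbf{Case 2.} \emph{There is $r$ with $E_r^{b,0}(\cF)=0$ for all $b$.}

Then $h^0(\cF[0,m])$ is bounded. So is
\[
h^2(\cF[0,m])\le h^2(\cV[0,m])=h^0((\cV^*\otimes\omega_Y)[-m,0]),
\]
by Lemma \ref{global}(1). Hence $h^1(\cF[0,m])$ is bounded.

No differential enters degree one from page $r$ on. So for $r\le a\le m-r$, the $a$-th graded piece of $H^1(\cF[0,m])$ is $E_{m-a}^{a,1}$. Suppose that $E_\infty^{a_0,1}\ne0$. Take $t_1=r$ and a large $m$ with $m-t_i\equiv a_0\pmod{n_{2t_i}}$ for $i\le l$, as in Remark \ref{nested}. By periodicity $E_{t_i}^{m-t_i,1}\ne0$, so $h^1(\cF[0,m])\ge l$. This is impossible for large $l$. So $H^1(\cF_\circ)=0$ by Lemma \ref{separated}, and hence $H^1(\cF\otimes\cR)=0$.
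\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
Take $q=p^e>4A^2\cdot D$ and put $E=F^e_*\OO(A)$. By duality, $E^*=F^e_*\OO((1-q)K_Y-A)$. Apply \eqref{slope} and Theorem \ref{langer}(2) to $E$, $E^*$ and $E\otimes E^*$, divide by $m$, and let $m\to\infty$. We find that $E$ and $E\otimes E^*$ are strongly $\alpha$-semistable, of slopes $\mu=A^2\cdot D/q$ and $0$.

Let $\cV$ be the kernel of the trace $E\otimes E^*\to\OO_Y$. It is strongly semistable of slope zero. By Theorem \ref{langer}(3), $\ch(E)$ is numerically $\exp(A/q)$ times a polynomial in the Chern classes of $Y$. So $\chi(\cV|_D)$ is a linear combination of $K_Y^2\cdot D$ and $c_2(Y)\cdot D$, and it vanishes by \eqref{chi}.

By Proposition \ref{vanishing}, $E\otimes\cR$ has an $\cR$-linear endomorphism of trace $1$. Its characteristic polynomial has coefficients in $H^0(\cR)=k$, and some root has multiplicity $r$ prime to $p$. The generalized eigenspace of this root is a direct summand of $E\otimes\cR$, of rank $r'\in\{r,2r\}$ over $\OO_\circ$.

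Write $E\otimes\cR=\cG_\circ$, where the lattice $\cG$ is $E|_\fY$ or an extension of two twists of $E|_\fY$ by multiples of $D$. Let $\cG'$ and $\cG''$ be the projections of $\cG$ to the summand and to its complement. By Lemma \ref{global}(2), $\deg\cG'\ge\mu\rk\cG'$ and $\deg\cG''\ge\mu\rk\cG''$. As $\cG\to\cG'\oplus\cG''$ is an isogeny, both are equalities. Hence
\[
r'\,(A^2\cdot D)/q=\deg\cG'\in\tfrac12\ZZ.
\]
So $q$ divides $4A^2\cdot D$, contrary to the choice of $q$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to show that $L$ is semiample when $L|_{\Supp\Delta^{>1}}$ is. If $L$ is big, this is Theorem \ref{big}. If $n(L)\le2$, it is Theorem \ref{small}. Otherwise $n(L)=3$ and $\nu(L)\in\{1,2\}$, which is excluded by Theorems \ref{two} and \ref{one}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
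For (1), apply the theorem to a positive Cartier multiple of $K_X+\Delta$. In (2), $L-(K_X+\Delta)$ is nef for every nef $L$.
\end{proof}

\section{Examples}\label{s:examples}

We justify Remark \ref{sharp}, starting with the ground field.

\begin{example}
Over an algebraically closed field which is not algebraic over a finite field, an abelian threefold carries a numerically trivial line bundle $L$ of infinite order. Both $L$ and $L-K_X$ are nef, but $L$ is not semiample. For examples with $L$ big, see \cite[Section 7]{MNW}.
\end{example}

For every $p$, Totaro \cite[Theorem 6.1]{Tot} constructed a smooth projective surface $T$ over $\Fp$ with a nef line bundle $N$ which is not semiample. The next example adapts \cite[Theorem 7.1]{Tot} and sharpens \cite[Example 7.1]{MNW}.

\begin{example}
Let $0<\epsilon<1$ be rational, and take $B$ ample on $T$ with $\epsilon B-K_T$ ample. Let $X=\PP(\OO\oplus\OO(B))$, with tautological class $\xi$ and negative section $S\sim\xi-B$. Then
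\[
-(K_X+(1+\epsilon)S)=(1-\epsilon)\xi+\epsilon B-K_T
\]
is ample. The line bundle $L=\xi+N$ is nef and big. It is not semiample, since $L|_S=N$.
\end{example}

In dimension four, some hypothesis on the singularities is necessary.

\begin{example}
Take $B$ ample with $B-K_T$ ample. On $\PP(\OO\oplus\OO(B)^{\oplus3})$, with tautological class $\xi$, let $x_1,x_2,x_3$ be the coordinate sections of $\xi-B$. Let $X=\{g(x_1,x_2,x_3)=0\}$, where $g$ defines a smooth plane quartic. Then $X$ is a normal Gorenstein fourfold with $K_X=K_T-B$. The line bundle $L=\xi+N$ is nef and big, and $L-K_X$ is ample. But $L$ restricts to $N$ on the section $x_1=x_2=x_3=0$, so it is not semiample.
\end{example}

\end{document}
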